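\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,linktoc=page]{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}

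\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{unnumberedtheorem}{Theorem}
\newtheorem{warning}{Warning}

\begin{document}
\title{Lie weights for Frobenius tori and Shafarevich finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y\to X$ be a smooth projective family over a number field. We prove that the Galois-generic $S$-integral points of $X$ lie in finitely many fibres of the period map, provided that the monodromy has no factor belonging to a Shimura variety of non-abelian type. Thus the Shafarevich conjecture holds outside a thin set that does not depend on $S$. This applies to hypersurfaces of every dimension and degree, and the proviso is unnecessary when $X$ is a surface. When the monodromy Lie algebra has Hodge level at least three, we also prove that the integral points with semisimple Galois representations are not Zariski dense. The proofs use the $p$-adic period map of Lawrence--Venkatesh at a prime where Frobenius generates a maximal torus. The key input is a theorem on the zero weights of such a torus in a graded Lie algebra, which takes the place of the usual inequalities between Hodge numbers.
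\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $K\subset\C$ be a number field and $f:Y\to X$ a smooth projective morphism, where $X$ is smooth and quasi-projective over a ring of integers $\cO_{K,S_0}$ and $X_K$ is geometrically connected. Fix a degree $i$ and consider the variation of Hodge structure $\mathbb V=R^if_*\Q$ on $X(\C)$. The general Shafarevich conjecture, an instance of the Lang--Vojta conjecture (see \cite{JL17,LV20}), predicts that $X(\cO_{K,S})$ lies in finitely many fibres of the period map for every finite set of places $S\supset S_0$. For abelian schemes this is Faltings' theorem \cite{Fal83}.

Let $M$ be the identity component of the Zariski closure of the monodromy of $\mathbb V$, and $\fg=\Lie M$. This Lie algebra is semisimple and carries a Hodge structure of weight zero \cite{Del71}, so
$$\fg_\C=\bigoplus_{j}\fg^j,\qquad \fg^j=\fg^{j,-j},\qquad F^j=\bigoplus_{k\geq j}\fg^k.$$
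The \emph{level} of $\fg$ is the largest $j$ with $\fg^j\neq0$.\footnote{For $\Q$-simple $\fg$ this is the notion of \cite{BKU24}. When there are several factors, we take the maximum of their levels.}

Following Lawrence--Venkatesh \cite{LV20}, integral points with a fixed Galois representation have their $p$-adic periods in one orbit of the centralizer of Frobenius. We choose $p$ \emph{after} the representation, so that Frobenius generates a maximal torus $T$ of the Zariski closure $H$ of the Galois image. The orbit is then tangent to the image $\fz$ of the zero weight space $\fg^T$ in $\fg/F^0$. The period map, on the other hand, is tangent to an abelian subspace $\fb\subset\fg^{-1}$. We prove that these two spaces cannot meet transversally in positive dimension.

\begin{unnumberedtheorem}[Theorem~\ref{weights}]
Let $\fg$ be a simple complex Lie algebra, graded by a cocharacter of a connected reductive group $H\subset\Aut\fg$. Let $T$ be any maximal torus of $H$, and $\fb\subset\fg^{-1}$ an abelian subspace. Assume that $\fg$ has level at least $3$, or that it has level at least $2$ and $\rk H=\rk\fg$. Then
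$$\fz+\fb=\fg/F^0\quad\Longrightarrow\quad\fz\cap\fb=0.$$
\end{unnumberedtheorem}

An infinitesimal form of the Ax--Schanuel theorem shows that a Zariski dense set of integral points would produce precisely the configuration that is excluded here (Theorem \ref{transverse} and Proposition \ref{orbit}).

To state the arithmetic consequences, let $\rho_{x,\ell}$ be the Galois representation on $H^i(Y_{\bar x},\Q_\ell)$, for $x\in X(K)$. Let $H_{x,\ell}$ be the identity component of the Zariski closure of its image. We call $x$ \emph{Galois-generic} if $H_{x,\ell}\supset M_{\Q_\ell}$ for at least one prime $\ell$. By Serre's form of Hilbert irreducibility, this holds outside a thin set. A $\Q$-simple factor of $\fg$ of level one defines an adjoint Shimura datum, and we call the factor \emph{exceptional} if this datum is not of abelian type. By \cite[\S2.3]{Del79}, this happens only for the types $E_6$, $E_7$ and certain forms of $D_n$ with $n\geq4$.

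\begin{unnumberedtheorem}[Theorem~\ref{generic}]
(Galois-generic case) Assume that $\fg$ has no exceptional factor, or that $\dim X_K\leq2$. For every $S$, the Galois-generic points of $X(\cO_{K,S})$ lie in finitely many fibres of the period map. In particular, there is a thin set $\mathcal T\subset X(K)$, independent of $S$, such that $X(\cO_{K,S})\setminus\mathcal T$ lies in finitely many fibres for every $S$.
\end{unnumberedtheorem}

In level at least three, the Galois image may be arbitrarily small as long as it is reductive. Call $x$ \emph{semisimple} if $\rho_{x,\ell}$ is semisimple for all $\ell$. The Grothendieck--Serre conjecture says that every point is semisimple.

\begin{unnumberedtheorem}[Theorem~\ref{semisimple}]
(Semisimple case) If $\fg$ has level at least $3$, the semisimple points of $X(\cO_{K,S})$ are not Zariski dense. If $\fg$ is also $\Q$-simple, there is a proper closed subset $E\subset X_\C$ such that, for every finite extension $K'/K$ and every $S$, the semisimple points of $X(\cO_{K',S})\setminus E$ lie in finitely many fibres of the period map.
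\end{unnumberedtheorem}

Thus, in level at least three, semisimplicity alone implies the non-density predicted by Lang and Vojta. Both theorems apply, for instance, to quintic threefolds (Corollary \ref{hyp}).

Our starting point is Kim's dimension inequality between global and local Selmer schemes \cite{Kim09}. Building on Coates--Kim \cite{CK10}, Martin \cite{Mar26} proved it for CM curves by counting the characters of the CM torus in a graded Lie algebra, and Zehavi \cite{Zeh26} has since proved it for all projective hyperbolic curves over $\Q$ with a rational base point. In higher dimension the unipotent fundamental group is often trivial, as it is for the space of smooth hypersurfaces, and one has to compare global and local representations in the reductive group $M$ instead. This is the method of \cite{LV20}, which gives non-density over $\Z[1/S]$ for hypersurfaces of sufficiently large dimension and degree; see \cite{BKU23} for the independence of the exceptional set from $S$. Lawrence--Sawin \cite{LS} and Kr\"amer--Maculan \cite{KM} obtain finiteness for subvarieties of abelian varieties. These works treat all integral points, but they need big monodromy and inequalities between Hodge numbers. For arbitrary families, the strongest result that we know of is the bound $O(B^\varepsilon)$ for the number of integral points of height at most $B$ \cite{ELV23}.

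We do not prove the full conjecture. Our theorems give no information on points that are neither Galois-generic nor semisimple, and in level two they cover only the Galois-generic points (see Warning \ref{warning}). Exceptional factors remain open when $\dim X_K\geq3$. What is new is that the rank, the Hodge numbers and the type of the monodromy are otherwise unrestricted.

Frobenius tori are due to Serre, and we compare them with the Hodge cocharacter as Pink does in \cite{Pin98}. The role of level three, together with Lemma \ref{generate}, comes from the work of Baldi--Klingler--Ullmo on Hodge loci \cite{BKU24}. Lemma \ref{ax} is the argument of Bl\'azquez-Sanz--Casale--Freitag--Nagloo \cite{BCFN}.

Section \ref{lie} contains the Lie theory, Section \ref{geo} the geometry of the period map, and Section \ref{arith} the Galois theory and the proofs of the finiteness theorems.

\section{Hodge Lie weights}\label{lie}
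We compare the zero weight space of a torus with the part of a representation on which the Hodge cocharacter has weight at least two. All groups in this section are defined over $\C$.

\subsection{Setup}
Let $H$ be a connected reductive group with a cocharacter $\mu$. For a representation $W$, let $W^j$ be the subspace where $\mu$ has weight $j$, and $F^jW=\bigoplus_{k\geq j}W^k$. The level of $W$ is the largest $j$ with $W^j\neq0$. For a maximal torus $T\subset H$, let $\pi_T:W\to W^T$ be the $T$-equivariant projection. The torus $T$ need not contain the image of $\mu$, but $\dim W^T$ is the same for all $T$. If $H$ is adjoint, every irreducible $W$ has $W^T\neq0$ and level at least $0$.

\begin{lemma}\label{generate}
A graded simple Lie algebra $\fh$ of level at least $3$ is generated by the spaces $\fh^j$ with $|j|\geq2$.
\end{lemma}
\begin{proof}
The subalgebra $\fk$ that they generate is spanned by a symmetric set of root spaces and the corresponding coroots. The Killing form is therefore non-degenerate on $\fk$, and $\fh=\fk\oplus\fm$ with $\fm=\fk^\perp\subset\fh^{-1}\oplus\fh^0\oplus\fh^1$. Since $[\fk,\fm]\subset\fm$, we get $[F^3\fh,\fm]=0$ by degrees. So the centralizer of $\fm$ in $\fk$ is non-zero. It is an ideal of $\fk$ commuting with $\fm$, hence an ideal of $\fh$. Thus $\fk=\fh$.
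\end{proof}

\begin{lemma}\label{zero}
Let $H$ be adjoint and simple of rank $r$, and let $W$ be a non-trivial irreducible representation.
\begin{enumerate}[(a)]
\item If $\fh$ has level at least $3$, then $\dim W^T\leq\dim F^2W$ and $\dim W^T\leq\dim W/F^{-1}W$.
\item If $\fh$ has level $2$, $\dim\fh^2=r$ and $W$ has level $3$, then $\dim W^T<\dim F^2W$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may take $T$ to contain $\mu$, and choose simple roots so that $\mu$ is dominant. Write $m(\nu)$ for the dimension of the weight space $W_\nu$. A vector of weight zero killed by a root vector $e_\alpha$ is also killed by $e_{-\alpha}$. Hence, for any set of roots $R$, the kernel of
\begin{equation}\label{raise}
W_0\longrightarrow\bigoplus_{\alpha\in R}W_\alpha,\qquad w\longmapsto(e_\alpha w)_\alpha
\end{equation}
is killed by the subalgebra generated by the $e_{\pm\alpha}$ with $\alpha\in R$. Part (a) follows from Lemma \ref{generate}, taking for $R$ the roots of degree $\geq2$, or those of degree $\leq-2$.

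In (b), the weights of $W$ lie in the root lattice and one of them has odd degree, so $\fh^1\neq0$. In types $G_2$ and $F_4$, the grading is then attached to a single simple root with coefficient $2$ in the highest root. This gives $\dim\fh^2=1$ for $G_2$ and $\dim\fh^2\in\{1,7\}$ for $F_4$, so these types do not occur. In types $B_r$ and $C_r$, the usual coordinates $\epsilon_j$ give $\mu=(1,\dots,1,0,\dots,0)$, say with $a$ entries equal to $1$.

Suppose the type is $A$, $D$, $E$ or $B$. In type $B_r$, the roots of degree two are the $\epsilon_j+\epsilon_k$ with $j<k\leq a$, so $r=\binom a2$ and $a,r\geq3$. In all these cases, the long roots generate a simple subalgebra $\fl$ of rank $r$, and the $r$ roots of degree two are long. All long roots have the same multiplicity in $W$. Applying (\ref{raise}) to the simple roots of $\fl$, we obtain
$$m(0)\leq\dim W^2+\dim W^{\fl}.$$
If $\fl=\fh$, the last term vanishes. In type $B_r$ we have $\fl=\mathfrak{so}_{2r}$, and the branching rule shows that $W^{\fl}=0$ unless the highest weight is a multiple of $\epsilon_1$. In that case $\dim W^{\fl}=1$, while $3\epsilon_1$ and $3\epsilon_2$ are both weights of degree three. So $\dim W^{\fl}<\dim W^3$ always, which proves (b) for these types.

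In type $C_r$ we have $a<r=\binom{a+1}2$, so $a\geq2$. There are $a$ long roots and $s=\binom a2=r-a$ short roots of degree two. Write $m_2$, $m_{11}$, $m_{211}$, $m_{1111}$ for the multiplicities of the Weyl orbits of $2\epsilon_1$, $\epsilon_1+\epsilon_2$, $2\epsilon_1+\epsilon_2+\epsilon_3$, $\epsilon_1+\dots+\epsilon_4$. If $\nu$ is not the highest weight, $W_\nu$ embeds in the sum of the $W_{\nu+\alpha}$ over the simple roots $\alpha$. For $\nu=0$ and $\nu=\epsilon_1+\epsilon_2$, this gives
$$m(0)\leq(r-1)m_{11}+m_2,\qquad m_{11}\leq m_2+2m_{211}+(r-3)m_{1111}.$$
Since $r-1=s+(a-1)$, it follows that
\begin{equation}\label{typeC}
m(0)\leq s\,m_{11}+a\,m_2+2(a-1)m_{211}+(a-1)(r-3)m_{1111}.
\end{equation}
The first two terms are the contribution of the roots to $W^2$. There are $2a(a-1)s>2(a-1)$ elements $2\epsilon_j+\epsilon_k\pm\epsilon_l$ with $j,k\leq a<l$ and $j\neq k$, and they have degree three. If $a=2$, the last term of (\ref{typeC}) vanishes. If $a\geq3$, then $s\geq a$, and there are $2s^2(s-1)>(a-1)(r-3)$ elements $\epsilon_j+\epsilon_k\pm\epsilon_l\pm\epsilon_n$ with $j<k\leq a<l<n$, which have degree two. So the right side of (\ref{typeC}) is the total multiplicity of a set of distinct elements of degree at least two, and we can choose this set to avoid the highest weight. Hence $m(0)<\dim F^2W$.
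\end{proof}

\subsection{Zero weights and horizontal directions}
Now let $\fg$ be a simple Lie algebra with adjoint group $G$, and assume that $H\subset G$. We abbreviate $F^j\fg$ to $F^j$.

\begin{prop}\label{three}
If $\fg$ has level at least $3$ and $\fg^T+F^{-1}=\fg$, then $\fg^T\cap F^{-1}\subset F^0$.
\end{prop}
\begin{proof}
By a constituent we mean an irreducible $H$-submodule of $\fg$. The hypothesis says that $W^T\to W/F^{-1}W$ is surjective for every constituent $W$. As $\fg$ is self-dual, this is equivalent to
\begin{equation}\label{inj}
\pi_T\text{ is injective on }F^2W\text{ for every constituent }W.
\end{equation}
Trivial constituents lie in $F^0$, so it suffices to prove
\begin{equation}\label{goal}
\dim W^T\leq\dim W/F^{-1}W\quad\text{for every non-trivial constituent }W.
\end{equation}
Indeed, the surjections are then bijections, and $W^T\cap F^{-1}W=0$. Condition (\ref{inj}) is open in $T$, and (\ref{goal}) does not depend on $T$. We may therefore replace $T$ by a general $H$-conjugate.

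\emph{Step 1: $H$ is adjoint.} A constituent with a weight $j$ satisfying $|j|\geq2$ has $W^T\neq0$, so the centre of $H$ acts trivially on it. By Lemma \ref{generate}, the centre acts trivially on $\fg$. Thus $H$ is a product of adjoint simple groups, and $T$ and $\mu$ decompose accordingly.

\emph{Step 2: tensor products.} Suppose that $H=H'\times H''$ and that $W=W'\otimes W''$ is a constituent with $F^2W'\neq0$. We claim that $W''$ is trivial. Since $F^2W'\otimes F^0W''\subset F^2W$, condition (\ref{inj}) forces $\pi_{T''}$ to be injective on $F^0W''$. But for a maximal torus containing $\mu''$, the space $F^0W''$ contains both the zero weight space and a highest weight vector. So $\dim F^0W''>\dim(W'')^{T''}$ unless $W''$ is trivial.

\emph{Step 3: a simple factor of level at least three.} Choose a constituent $W$ of level $k\geq3$ and a simple factor $H_1$, of rank $r$, that acts non-trivially on it. Write $W=W_1\otimes W''$, where $W_1$ is a representation of $H_1$. Levels add, so one of the two tensor factors has level at least two, and the other is trivial by Step 2. Hence $W=W_1$.

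Fix $0\neq w\in F^kW$. Since $H_1w$ spans $W$ and $T$ is general, $w$ has a non-zero component in every weight space of $T_1=T\cap H_1$. Let $t\in\Lie T_1\cap F^{2-k}\fh_1$. Then $tw\in F^2W$ and $\pi_T(tw)=0$, so $tw=0$ by (\ref{inj}). Every weight of $W$ therefore vanishes on $t$, and $t=0$. Consequently,
$$r\leq\dim\fh_1/F^{2-k}\fh_1=\dim F^{k-1}\fh_1\leq\dim F^2\fh_1\leq r,$$
where the last inequality is (\ref{inj}) for the constituent $\fh_1$. If $\fh_1$ had level at most two, we would get $k=3$ and $\dim\fh_1^2=r$. Lemma \ref{zero}(b) would then contradict (\ref{inj}). So $\fh_1$ has level at least three.

\emph{Step 4: $H=H_1$.} By Lemma \ref{zero}(a), every non-trivial irreducible representation of $H_1$ has $F^2\neq0$. Let $\fm$ be the sum of the constituents on which $H_1$ acts non-trivially. By Step 2, the other factors of $H$ act trivially on $\fm$. We have $\fg=\fg^{H_1}\oplus\fm$ and $[\fg^{H_1},\fm]\subset\fm$, so the subalgebra generated by $\fm$ is a non-zero ideal, and equals $\fg$. Hence there are no other factors, and (\ref{goal}) is Lemma \ref{zero}(a).
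\end{proof}

\begin{theorem}\label{weights}
Let $\fz$ be the image of $\fg^T$ in $\fg/F^0$, and let $\fb\subset\fg^{-1}\subset\fg/F^0$ be an abelian subspace. Assume that $\fg$ has level at least $3$, or that it has level at least $2$ and $\rk H=\rk\fg$. If $\fz+\fb=\fg/F^0$, then $\fz\cap\fb=0$.
\end{theorem}
\begin{proof}
In level at least three, this follows from Proposition \ref{three}. Suppose that $\rk H=\rk\fg$, so that $\fa=\fg^T$ is abelian. Its associated graded for the filtration $F$ is an abelian graded subalgebra $\gr\fa\subset\fg$. The assumption $\fz+\fb=\fg/F^0$ gives
$$\gr^j\fa=\fg^j\quad(j\leq-2),\qquad\gr^{-1}\fa+\fb=\fg^{-1}.$$
An element $\xi\in\fz\cap\fb$ lies in $\gr^{-1}\fa\cap\fb$. It commutes with $\gr\fa$ and with $\fb$, hence with the nilradical $\bigoplus_{j<0}\fg^j$. The invariants of this nilradical in the irreducible representation $\fg$ form an irreducible $\fg^0$-module, which is $\fg^{-k}$ for $k$ the level. As $k\geq2$ and $\xi$ has degree $-1$, we conclude that $\xi=0$.
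\end{proof}

\begin{warning}\label{warning}
In level two the rank hypothesis cannot be dropped. Let $H=\mathrm{PGL}_2$ with its fundamental coweight, let $V=\Sym^2\oplus\Sym^2\oplus\,\C^{m-2}$ with $m\geq2$, and let $\fg=\mathfrak{so}(V)$. The Hodge numbers $(2,m,2)$ are those of a surface with $p_g=2$. The constituents of $\fg$ are one copy of $\Sym^4$ and some copies of $\Sym^2$ and $\C$. For general $T$, the space $\fz$ is therefore a hyperplane in $\fg/F^0$ that does not contain $\fg^{-1}$. The bracket is a symplectic form on the $2m$-dimensional space $\fg^{-1}$, and any Lagrangian $\fb\not\subset\fz$ violates the conclusion of the theorem.
\end{warning}

\section{Transversality}\label{geo}
We show that if the period map sends a Zariski dense formal germ into the orbit of a subgroup, then this orbit is transverse to the period map. In this section $X$ stands for $X_\C$, and we assume that the Zariski closure of the monodromy is connected.

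\subsection{The frame bundle}
The monodromy Lie algebras form a subvariation of $\End\mathbb V$. Let $\cG$ be the corresponding algebraic bundle of Lie algebras, with its flat connection and its Hodge filtration. Fix $o\in X(\C)$, and put $\fg=\cG_o$ and $G=(\Aut\fg)^0$. The monodromy of $\cG$ is Zariski dense in $G$. The pairs $(x,g)$, where $g:\fg\to\cG_x$ is an isomorphism of Lie algebras, form an algebraic variety. Its connected component $P$ through $(o,\mathrm{id})$ is a $G$-torsor over $X$. The connection is given by an algebraic $\fg$-valued $1$-form $\omega$ on $P$, which satisfies $d\omega+\frac12[\omega,\omega]=0$ and whose kernel is the space of horizontal vectors.

Every derivation of $\fg$ is inner, so each filtration $g^{-1}F_x$ is split by a cocharacter of $G$, whose conjugacy class is locally constant. We obtain a $G$-equivariant morphism
$$\varpi:P\longrightarrow\check D=G\cdot F_o,\qquad(x,g)\longmapsto g^{-1}F_x.$$
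The tangent space of $\check D$ at a point $F$ is $\fg/F^0$. By Griffiths transversality and flatness, for $y\in P$ and $F=\varpi(y)$, the space $\fb_y=d\varpi(\ker\omega_y)$ is contained in $F^{-1}/F^0$ and is abelian in $\gr_F\fg$.

\subsection{Dense germs}
A \emph{dense germ} at $o$ is a dominant morphism $\Spec\C[[t_1,\dots,t_m]]\to X$ that sends the closed point to $o$. It has a unique horizontal lift $\gamma$ to $P$ through $(o,\mathrm{id})$, and $\varpi\circ\gamma$ is its \emph{period map}. Let $Q\subset P$ be the Zariski closure of the image of $\gamma$, and let $\cD$ be the $\C(Q)$-vector space of rational vector fields on $Q$ killed by $\omega$. The next lemma is the core of the proof of \cite[Theorem A]{BCFN}. We give the argument because we need this infinitesimal form.

\begin{lemma}\label{ax}
Every rational function on $Q$ killed by $\cD$ is constant, and $\omega(T_yQ)=\fg$ for general $y\in Q$.
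\end{lemma}
\begin{proof}
The map $\gamma$ embeds $\C(Q)$ in the fraction field $L$ of $\C[[t_1,\dots,t_m]]$. Since $\gamma$ is horizontal, each $\partial/\partial t_j$ restricts on $\C(Q)$ to an element of $\cD\otimes L$. A function killed by $\cD$ thus has all its partial derivatives equal to zero, and is constant.

For $\delta\in\cD$ and any vector field $\eta$ on $Q$, the structure equation reads $\delta(\omega(\eta))=\omega([\delta,\eta])$. So the subspace $\omega(TQ)\subset\fg\otimes\C(Q)$ is stable under $\cD$. The ratios of its Pl\"ucker coordinates are killed by $\cD$, and therefore it equals $\fk\otimes\C(Q)$ for a subspace $\fk\subset\fg$. Applying the structure equation to vector fields on which $\omega$ is constant shows that $\fk$ is a subalgebra.

Suppose $\fk\neq\fg$. The algebraic hull of $\fk$ has derived algebra $[\fk,\fk]$, and $\fg$ is perfect, so $\fk\subset\Lie G'$ for a proper closed subgroup $G'\subset G$. The image of $Q$ in $P/G'$ is then generically horizontal, and it dominates $X$. Over a dense open subset of $X$, it is a horizontal finite \'etale multisection. A subgroup of finite index in the monodromy therefore fixes a point of $G/G'$, which contradicts its Zariski density in $G$.
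\end{proof}

\subsection{Main transversality statement}
\begin{theorem}\label{transverse}
Let $A\subset G$ be a closed subgroup, and suppose that the period map of some dense germ at $o$ has image in $A\cdot F_o$. Let $\fg_1$ be a simple factor of $\fg$, filtered by $F_o$, and let $\fz$ be the image of $\Lie A$ in $\fg_1/F^0$. Then there is an abelian subspace $\fb\subset\gr^{-1}\fg_1$ with $\dim\fb\leq\dim X$ such that either $\fb=\fg_1/F^0$, or
$$\fz+\fb=\fg_1/F^0\qquad\text{and}\qquad\fz\cap\fb\neq0.$$
\end{theorem}
\begin{proof}
The decomposition of $\fg$ into simple factors decomposes $\check D$ as a product. Let $\varpi_1:P\to\check D_1$ be the component of $\varpi$ belonging to $\fg_1$, and let $O\subset\check D_1$ be the image of $A\cdot F_o$. A dense open subset of $Q$ maps to $O$. Take a general $y\in Q$, and put $\fb=d\varpi_1(\ker\omega_y)$. Lemma \ref{ax} gives $T_yP=T_yQ+\ker\omega_y$, and $d\varpi_1$ is surjective by equivariance. Hence
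$$T_{\varpi_1(y)}\check D_1=d\varpi_1(T_yQ)+\fb,\qquad d\varpi_1(T_yQ)\subset T_{\varpi_1(y)}O.$$
If $\varpi_1$ is constant on $Q$, then $\fb$ is the whole tangent space. Otherwise, the first assertion of Lemma \ref{ax} shows that $d\varpi_1(T_yQ\cap\ker\omega_y)\neq0$, and this space lies in both $\fb$ and $T_{\varpi_1(y)}O$. Finally, translating by an element of $A$ moves $\varpi_1(y)$ to the base point of $O$, where the tangent space of $O$ is $\fz$.
\end{proof}

\section{Frobenius tori and finiteness}\label{arith}
We first choose a prime adapted to the Galois representations of a dense set of integral points. We then use it to construct a dense germ inside an orbit of the centralizer of a torus, and apply the two previous sections.

\subsection{Galois images}
For an irreducible subvariety $Z\subset X_\C$, let $\fg_Z\subset\fg$ be the monodromy Lie algebra of a desingularization of $Z$. It is unchanged by generically finite covers. By the theorem of the fixed part, $\fg_Z=0$ if and only if the period map is constant on $Z$.

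We call $X$ \emph{prepared} over $\cO_{K,S}$ if $3$ is invertible, the relative Hodge and de Rham cohomology sheaves of $f$ are locally free, and $\pi_1(X)$ acts trivially modulo $3$ on $R^if_*\Z_3/\mathrm{torsion}$. The eigenvalues of any element of $\pi_1(X)$ then generate a torsion-free group. In particular, the Zariski closures of the geometric monodromy and of the images of the $\rho_{x,3}$ are connected.

\begin{lemma}\label{prepare}
Let $\Sigma\subset X(\cO_{K,S})$, and let $Z$ be an irreducible component of its Zariski closure in $X_K$. After enlarging $K$ and $S$, there is a morphism $X'\to X$, generically finite onto $Z$ over $K$, such that $X'$ is prepared for the pulled-back family and the points of $X'(\cO_{K,S})$ above $\Sigma$ are Zariski dense.
\end{lemma}
\begin{proof}
The component $Z$ is geometrically irreducible because its $K$-points are dense. Take a projective resolution of $Z$. After enlarging $S$, it extends to a smooth $\cO_{K,S}$-scheme that is projective over $X$. The points of $\Sigma$ in the locus where the resolution is an isomorphism lift to integral points, by properness. Now pass to the finite \'etale cover that trivializes the local system modulo $3$. By the theorems of Chevalley--Weil and Hermite, all our points lift to it over a single finite extension of $K$, and the lifts are dense in one of its geometric components. A last enlargement of $S$ gives the local freeness.
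\end{proof}

From now until Proposition \ref{orbit}, assume that $X$ is prepared. For $x\in X(K)$, let $\fg_{x,p}\subset\End H^i(Y_{\bar x},\Q_p)$ be the geometric monodromy Lie algebra. It is stable under the Galois action. Let $\overline H_{x,p}$ be the image of $H_{x,p}$ in $\Aut\fg_{x,p}$. This group is reductive if and only if $\fg_{x,p}$ is a semisimple Galois representation, which is the case whenever $x$ is semisimple.

For an algebraic group $B$, let $s(B)$ be the rank of a maximal semisimple subalgebra of $\Lie B$. We will use the theorems of Serre and Hui \cite[Theorems 1.4 and 3.19]{Hui13}: for every closed point $x$ of $X_K$, both $\rk H_{x,p}$ and $s(H_{x,p})$ are independent of $p$.\footnote{They are stated for semisimple compatible systems. Semisimplification divides the group by its unipotent radical, and so changes neither number.}

\begin{lemma}\label{maxrank}
If $x$ is Galois-generic, then $\overline H_{x,p}$ is reductive of rank $\rk\fg$ for every prime $p$.
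\end{lemma}
\begin{proof}
Let $\Pi_p$ be the identity component of the Zariski closure of the image of $\pi_1(X_K)$, so that $\Pi_p=M_{\Q_p}H_{x,p}$. By assumption, $H_{x,\ell}=\Pi_\ell$ for some $\ell$. By \cite[\S10.6]{Ser89}, applied through a generically finite map to affine space, there is a closed point $y$ with $H_{y,p}=\Pi_p$. Hence
$$s(H_{x,p})=s(H_{x,\ell})=s(\Pi_\ell)\geq s(H_{y,\ell})=s(H_{y,p})=s(\Pi_p).$$
The Lie algebra of $\Pi_p$ is the product of its semisimple ideal $\fg_{x,p}$ and the centralizer of that ideal. The inequality therefore forces $s(\overline H_{x,p})=\rk\fg$. A proper parabolic subgroup of the adjoint group has $s<\rk\fg$, so it cannot contain $\overline H_{x,p}$. By the Borel--Tits theorem, $\overline H_{x,p}$ is reductive.
\end{proof}

For $x\in X(\cO_{K,S})$ and $v\notin S$, let $P_{x,v}\in\Z[t]$ be the characteristic polynomial of Frobenius on the $i$-th cohomology of the reduction of $Y_x$. We recall Serre's argument on Frobenius tori (cf.\ \cite[\S3]{Pin98}).

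\begin{lemma}\label{torus}
For all places $v$ of degree one outside a set of density zero, the roots of $P_{x,v}$ generate a free abelian group of rank $\rk H_{x,3}$.
\end{lemma}
\begin{proof}
Let $\alpha_1,\dots,\alpha_b$ be the roots, and let $p$ be the norm of $v$. The group that they generate is torsion-free, and its rank is at most $\rk H_{x,3}$. A monomial in the $\alpha_j$ is a unit away from $p$, and all its archimedean absolute values are equal. By Kronecker's theorem, it equals $1$ if and only if its valuations above $p$ vanish. The $p$-adic valuations of the $\alpha_j$ are rational numbers in $[0,i]$ with denominators at most $b$. So only finitely many lattices $R\subset\Z^b$ occur as the lattice of multiplicative relations, as $v$ varies.

Suppose that $\Z^b/R$ has rank less than $\rk H_{x,3}$. The elements of $H_{x,3}$ whose eigenvalues, in some order, satisfy the relations $R$ form a proper closed subset, stable under conjugation. As $H_{x,3}$ is the full Zariski closure of the Galois image and is connected, this subset has Haar measure zero in the image. Chebotarev's theorem finishes the proof.
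\end{proof}

\subsection{From Galois representations to a single orbit}
Let $\cV$ be the $i$-th relative de Rham cohomology of $f$. The bundle $\cG$ of Section \ref{geo} is the annihilator in $\End\cV$ of the flat global sections of all $\cV^{\otimes m}$. Indeed, $M$ is reductive and $\mathbb V$ is self-dual, so $M$ is the stabilizer of its invariants in the tensor powers. In particular, $\cG$ is defined over $K$.

\begin{lemma}\label{compare}
Let $v\notin S$ satisfy $K_v=\Q_p$, and let $x\in X(\cO_{K,S})$. The crystalline comparison isomorphism at $v$ identifies $D_\cris(\fg_{x,p})$ with $\cG_x\otimes_K\Q_p$.
\end{lemma}
\begin{proof}
Let $\overline Y_m$ be a smooth projective compactification over $K$ of the $m$-fold fibre power of $Y_K$ over $X_K$. By \cite[Th\'eor\`eme 4.1.1]{Del71}, the monodromy invariants in $H^i(Y_x)^{\otimes m}$ are the image of
$$H^{mi}(\overline Y_m)\longrightarrow H^{mi}(Y_x^m)\longrightarrow H^i(Y_x)^{\otimes m}.$$
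This holds in Betti cohomology, and hence in \'etale and de Rham cohomology. The de Rham comparison isomorphism is functorial, multiplicative and compatible with the crystalline one \cite{Bei13}. So it matches the invariants on the two sides, and therefore their annihilators.
\end{proof}

\begin{prop}\label{orbit}
Let $\Sigma\subset X(\cO_{K,S})$ be Zariski dense, and assume that $\overline H_{x,p}$ is reductive for all $x\in\Sigma$ and all $p$. Then there are a point $o\in\Sigma$, a connected reductive subgroup $H\subset G=(\Aut\cG_{o,\C})^0$ and a maximal torus $T\subset H$ such that
\begin{enumerate}[(a)]
\item $\rk H=\rk\overline H_{o,p}$ for some $p$, and $F_o$ is split by a cocharacter of $H$;
\item the period map of some dense germ at $o$ has image in $Z_G(T)\cdot F_o$.
\end{enumerate}
\end{prop}
\begin{proof}
If $\Sigma$ is divided into finitely many parts, one of them is Zariski dense. We replace $\Sigma$ by such a part several times.

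\emph{Step 1: the prime.} By Faltings' lemma \cite[Lemma 2.3]{LV20}, the semisimplifications of the $\rho_{x,3}$ fall into finitely many isomorphism classes, and we may assume that there is only one. Then $P_v=P_{x,v}$ is independent of $x\in\Sigma$. By Chebotarev's theorem, so is the semisimplification of $\rho_{x,p}$, for every $p$. Choose a place $v\notin S$ as in Lemma \ref{torus}, with $K_v=\Q_p$ and $p>3$. Fix an isomorphism of fields $\overline\Q_p\simeq\C$ that is compatible with the two embeddings of $K$.

Each $\fg_{x,p}$ is a semisimple subrepresentation of $\End\rho_{x,p}$, whose composition factors are fixed. We may therefore assume that the Galois representations $\fg_{x,p}$ are all isomorphic. We may also assume that $\Sigma$ lies in one residue disc at $v$.

\emph{Step 2: the germ.} The residue disc is the set of $\Q_p$-points of a closed polydisc of radius $|p|$. Let $R$ be its affinoid algebra. The Gauss--Manin connection trivializes $\cV$ over $R$, and the resulting identifications between the fibres commute with the crystalline Frobenius $\varphi$ \cite[\S3.3]{LV20}. The horizontal subbundle $\cG$ is trivialized as well. Its Hodge filtration gives a morphism $\Phi$ from $\Spec R$ to a variety of flags in a fixed Lie algebra $\fg$. By Lemma \ref{compare}, the filtered $\varphi$-module $D_\cris(\fg_{x,p})$ is $(\fg,\varphi,\Phi(x))$. Hence $\Phi(\Sigma)$ lies in a single orbit of the centralizer $C$ of $\varphi$ in $\GL(\fg)$.

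The closure of $\Sigma$ in the Noetherian scheme $\Spec R$ has finitely many irreducible components. Choose one, $N$, with its reduced structure, such that $\Sigma\cap N$ is Zariski dense in $X$. The set $\Sigma\cap N$ is dense in $N$, so it contains a regular point $o$ of $N$. The ring of functions of $N$ injects into $\widehat\cO_{N,o}\simeq\Q_p[[t_1,\dots,t_m]]$, so the spectrum of the latter dominates $X_{\Q_p}$. Since $\Q_p[[t_1,\dots,t_m]]\otimes_{\Q_p}\C$ injects into $\C[[t_1,\dots,t_m]]$, we obtain a dense germ at $o$. Identify $\fg$ with the fibre of $\cG$ at $o$. The period map of the germ is the restriction of $\Phi$. It has image in the closure of $C\cdot F_o$, and hence in the open subset $C\cdot F_o$ of this closure.

\emph{Step 3: the torus.} All objects of the Tannakian category generated by $\rho_{o,p}$ are crystalline at $v$, so $D_\cris$ is a fibre functor on it. Its automorphism group $H'\subset\GL(\cV_o\otimes\Q_p)$ is an inner form of the Zariski closure of the Galois image. It contains $\varphi$, which is linear because $K_v=\Q_p$, and it normalizes $\fg$ by Lemma \ref{compare}. Let $H\subset G$ be the image of $(H')^0$ over $\C$. It is isomorphic to $\overline H_{o,p}$ over $\C$, so it is reductive. The Hodge filtration is an exact tensor filtration of the fibre functor, so it is split on $\fg$ by a cocharacter $\mu$ of $H$ \cite[IV.2.4]{Saa72}. This gives (a).

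By \cite{KM74}, the characteristic polynomial of $\varphi$ on $\cV_o\otimes\Q_p$ is $P_v$. By the choice of $v$, the semisimple part of $\varphi$ generates a Zariski dense subgroup of a torus of dimension $\rk H_{o,3}=\rk H_{o,p}$. This torus is thus maximal in $H'$, and its image $T$ is a maximal torus of $H$. In particular, $\varphi$ acts on $\fg$ through an element of $H$, and $Z_G(\varphi)\subset Z_G(T)$.

\emph{Step 4: passing from $C$ to $G$.} We use a tangent space argument of Richardson \cite{Ric67}. The trace form gives a decomposition $\mathfrak{gl}(\fg)=\fg\oplus\fg^\perp$, which is stable under $G$, and hence under $\varphi$ and $\mu$. Let $c\in\Lie C$ be congruent to an element $\xi\in\fg$ modulo $F^0\mathfrak{gl}(\fg)$. The projection of $c$ to $\fg$ is fixed by $\varphi$ and is congruent to $\xi$ modulo $F^0\fg$. So the scheme $C\cdot F_o\cap G\cdot F_o$ has the same tangent space at $F_o$ as its smooth subscheme $Z_G(\varphi)\cdot F_o$, and the two coincide near $F_o$. The period map of our germ lands in this intersection, which proves (b).
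\end{proof}

\subsection{Finiteness}
We return to a general $X$. The case of abelian type is a known consequence of Faltings' theorem (cf.\ \cite{Ull04}).

\begin{lemma}\label{abelian}
If $\fg$ has a $\Q$-simple factor of level one that is not exceptional, then $X(\cO_{K,S})$ is not Zariski dense.
\end{lemma}
\begin{proof}
The Shimura datum of this factor is the adjoint datum of one of Hodge type. Arithmetic subgroups of the adjoint group are commensurable, so the period map of the factor induces a non-constant holomorphic map from a finite \'etale cover $X'$ of $X_\C$ to some $\mathcal A_{g,3}$. It is algebraic by Borel's theorem \cite{Bor72}. After enlarging $K$ and $S$, the cover is defined over $\cO_{K,S}$ and all the original integral points lift to it. The map $X'\to\mathcal A_{g,3}$ is defined over a finitely generated normal ring $\cO_{K,S}\subset\Lambda\subset\C$, and $\mathcal A_{g,3}(\Lambda)$ is finite by \cite{Fal83,Fal84}. So the lifts lie in finitely many fibres of a non-constant map.
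\end{proof}

\begin{theorem}\label{generic}
Assume that $\fg$ has no exceptional factor, or that $\dim X_K\leq2$. For every $S$, the Galois-generic points of $X(\cO_{K,S})$ lie in finitely many fibres of the period map. In particular, there is a thin set $\mathcal T\subset X(K)$, independent of $S$, such that $X(\cO_{K,S})\setminus\mathcal T$ lies in finitely many fibres for every $S$.
\end{theorem}
\begin{proof}
Let $Z$ be an irreducible component of the Zariski closure of the Galois-generic integral points. We must show that $\fg_Z=0$. Take $X'$ as in Lemma \ref{prepare}. At each of the lifted points $x$, some $H_{x,\ell}$ contains $M_{\Q_\ell}$. Hence $x$ is Galois-generic for $X'$ too. Since $H_{x,\ell}$ normalizes $\fg_Z\otimes\Q_\ell$, we also see that $\fg_Z$ is an ideal of $\fg$.

By Lemma \ref{maxrank}, Proposition \ref{orbit} applies to $X'$, and the group $H$ has maximal rank. Let $\fg_1$ be a simple factor of $\fg_Z\otimes\C$, and apply Theorem \ref{transverse} with $A=Z_G(T)$. If $\fg_1$ had level at least two, the first alternative would be impossible. The second would contradict Theorem \ref{weights}, applied to the image of $H$ in $\Aut\fg_1$. So $\fg_1$ has level at most one. Moreover, $\dim\fz\leq\rk\fg_1$, so both alternatives give
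\begin{equation}\label{codim}
\dim Z>\dim\fg_1^{-1}-\rk\fg_1.
\end{equation}

Suppose that $\fg_Z$ has a $\Q$-simple factor. Its level cannot be zero, since its monodromy would then be discrete in a compact group, hence finite. So its level is one, and it is exceptional by Lemma \ref{abelian} for $X'$. It is also a factor of $\fg$, which contradicts the first assumption. Under the second assumption, choose a complex factor $\fg_1$ of it of level one. In types $D_n$, $E_6$ and $E_7$, the right side of (\ref{codim}) is at least $n-2\geq2$, $10$ and $20$ respectively. So $\dim Z\geq3$, again a contradiction.

For the last assertion, fix $\ell$. By \cite[\S10.6]{Ser89}, outside a thin set $\mathcal T$ the image of $\rho_{x,\ell}$ equals the image of $\pi_1(X_K)$, so that $x$ is Galois-generic.
\end{proof}

\begin{theorem}\label{semisimple}
If $\fg$ has level at least $3$, the semisimple points of $X(\cO_{K,S})$ are not Zariski dense. If $\fg$ is also $\Q$-simple, there is a proper closed subset $E\subset X_\C$ such that, for every finite extension $K'/K$ and every $S$, the semisimple points of $X(\cO_{K',S})\setminus E$ lie in finitely many fibres of the period map.
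\end{theorem}
\begin{proof}
Let $Z$ be an irreducible component of the Zariski closure of the semisimple points of $X(\cO_{K',S})$. Semisimplicity is preserved by finite extensions of the ground field, so Proposition \ref{orbit} applies to the variety $X'$ of Lemma \ref{prepare}. For a simple factor of $\fg_Z\otimes\C$ of level at least three, Theorem \ref{transverse} with $A=Z_G(T)$ would contradict Theorem \ref{weights}. Hence $\fg_Z$ has level at most two. This gives the first assertion.

Now let $\fg$ be $\Q$-simple, and consider the variation of Hodge structure $\cG$, on a finite \'etale cover where the monodromy group is connected. Its generic Mumford--Tate group is the adjoint group of $\fg$, which is simple. By \cite[Theorem 1.5]{BKU24}, in level at least three the union of its strict special subvarieties of positive period dimension is a proper Zariski closed subset. Let $E$ be its image in $X_\C$. If $Z\not\subset E$ and $\fg_Z\neq0$, then $Z$ is Hodge generic for $\cG$. By \cite[Theorem 1]{And92}, $\fg_Z$ is then an ideal of $\fg$, so $\fg_Z=\fg$ has level at least three. This is impossible, so the period map is constant on every component $Z\not\subset E$.
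\end{proof}

Finally, let $U_{n,d}$ be the space of smooth hypersurfaces of degree $d$ in $\mathbf P^{n+1}$. Its $S$-integral points are the hypersurfaces with smooth reduction outside $S$. A thin subset of $U_{n,d}(K)$ has density zero when the points are ordered by height \cite[Chapter 13]{Ser89}.

\begin{cor}\label{hyp}
Let $n\geq2$ and $d\geq2$.
\begin{enumerate}[(a)]
\item There is a thin set $\mathcal T\subset U_{n,d}(K)$ such that, for every $S$, the set $U_{n,d}(\cO_{K,S})\setminus\mathcal T$ meets only finitely many projective equivalence classes over $\overline K$.
\item If $n\geq3$ and $d\geq6$, or if $(n,d)=(3,5)$, there is a proper closed subset $E\subset U_{n,d,\C}$ such that, for every $K$ and $S$, the semisimple points of $U_{n,d}(\cO_{K,S})\setminus E$ lie in finitely many such classes.
\end{enumerate}
\end{cor}
\begin{proof}
All smooth quadrics are equivalent. For cubic surfaces, (a) holds with $\mathcal T=\emptyset$ by \cite{Sch85}. In the other cases, $\fg$ is the symplectic or orthogonal Lie algebra of the primitive cohomology \cite{Bea86}, and it is absolutely simple. It is not exceptional: in the orthogonal case, level one occurs only for Hodge numbers $(1,*,1)$, which are of abelian type by the Kuga--Satake construction. For the pairs in (b), the level is at least three \cite[Corollary 1.6]{BKU24}.

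By the infinitesimal Torelli theorem \cite{Fle86}, the kernel of the differential of the period map is the tangent space to the $\mathrm{PGL}_{n+2}$-orbit. An irreducible subvariety on which the period map is constant therefore lies in one orbit. The proofs of Theorems \ref{generic} and \ref{semisimple} place the points in question on finitely many such subvarieties.
\end{proof}

\end{document}
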